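# The K(π,1) property of arrangements is not combinatorial

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct pairs of complex line arrangements with isomorphic intersection lattices such that one complement is aspherical and the other is not. The same spaces are complements of toric arrangements with the same characters and the same poset of layers. The two members of each pair are Galois conjugate. So asphericity of a smooth variety is not invariant under Galois conjugation, and the group of a K(π,1) arrangement need not be good in the sense of Serre.

## 1. Introduction

The basic question about hyperplane and toric arrangements is how much of the topology of the complement is determined by the combinatorics. The combinatorics is the intersection lattice in the first case and the poset of layers in the second. A long-standing instance of this question is:

> Is asphericity of the complement (the K(π,1) property) determined by the combinatorics?

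See Falk and Randell [FR2, §3] for the K(π,1) problem, and [Ma] for an explicit statement of the question.

**Previous results.** Asphericity is known for several classes:

- supersolvable arrangements (see [FR2]) and their toric analogues [BD];
- real simplicial arrangements [De];
- complex and affine reflection arrangements [Be, PS];
- arrangements satisfying certain curvature conditions [Fa, GH].

It does not follow from freeness [ER], and it does not pass to restrictions [AMR].

Rybnikov [Ry] showed that the intersection lattice does not determine the fundamental group. This was later shown for Galois conjugate arrangements [ACGM], for real arrangements [AGV], and for the profinite completion of the group [Su]. To my knowledge, no pair with the same lattice has been shown to differ in asphericity.

For toric arrangements, the poset of layers determines the rational cohomology ring [CDDMP] but not the integral one [Pa2]. Pagaria [Pa1] showed that the poset and the characters together determine the associated graded of the integral ring. He also studied the space of all arrangements with given characters and poset. He proved that the complement is constant up to diffeomorphism on each connected component of this space, and that the space can be disconnected. We show that asphericity can change from one component to another.

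**Results.** Let $N\ge3$ and $d$ be integers, and let $\zeta=e^{2\pi i/N}$. Let $\mathcal A_{N,d}$ be the arrangement of $3N$ lines in $\mathbb{CP}^2$ defined by
$$
z_1z_2z_3\prod_{\omega^N=1,\ \omega\ne1}(z_1-\omega z_2)(z_2-\omega z_3)(\zeta^dz_3-\omega z_1)=0 .
$$
This is the full monomial arrangement with three lines deleted, a triangular arrangement in the sense of [MV]. Its complement is
$$
M_{N,d}=\{u\in(\mathbb C^*)^3:\ u_1u_2u_3=\zeta^d,\ \text{no }u_j\text{ is a nontrivial $N$-th root of unity}\}.
$$
So $M_{N,d}$ is also the complement of a toric arrangement $\Delta_{N,d}$ in $(\mathbb C^*)^2$, whose characters are $u_1$, $u_2$ and $u_1u_2$.

Write $\|n\|$ for the distance from an integer $n$ to $N\mathbb Z$.

**Theorem 1.**

(a) $M_{N,2}$ is not aspherical.

(b) If $\|d\|\ge260$, then $M_{N,d}$ is aspherical.

**Corollary 2.** *Let $N\ge521$ be odd and let $d=(N-1)/2$.*

1. *The arrangements $\mathcal A_{N,d}$ and $\mathcal A_{N,2}$ have isomorphic intersection lattices. The first is K(π,1) and the second is not. The same holds for their cones in $\mathbb C^3$.*
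2. *The toric arrangements $\Delta_{N,d}$ and $\Delta_{N,2}$ have the same characters and the same poset of layers. The first is K(π,1) and the second is not.*
3. *The aspherical smooth affine surface $M_{N,d}$ has a Galois conjugate that is not aspherical.*
4. *For $G=\pi_1(M_{N,d})$ and every prime $\ell$, we have $H^3(G;\mathbb F_\ell)=0$ but $H^3(\widehat G;\mathbb F_\ell)\ne0$. Thus $G$ is not good in the sense of Serre.*

Part (a) of the theorem is the simple triangle obstruction of Falk and Randell [FR1]. The new content is part (b). Its proof uses no computer calculation, and the constant 260 has not been optimized.

**Method.** An infinite cover of $M_{N,d}$ is the complement of a complexified real arrangement. Following Falk [Fa] and Charney–Davis [CD], we model its universal cover by a polygonal complex lying over the real plane. An essential sphere then gives a sphere folded onto that plane.

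Falk's test assigns weights to the corners of chambers. We instead cut the sphere along its folds and assign weights to the corners of the resulting sheets. This forces some sheet to be essentially a triangle. Finally, the signs of the exponents in the local braid relations show that no such sheet exists.

## 2. The real picture and the easy implications

All congruences are modulo $N$ unless stated otherwise. Let $E\subset\mathbb R^3$ be the Euclidean plane $x+y+z=d$. Consider the lines
$$x=n,\qquad y=n,\qquad z=n\qquad(n\in\mathbb Z,\ n\not\equiv0),$$
and call $n$ the *index* of such a line. These lines divide $E$ into vertices, edges and bounded convex chambers.

The vertices are the integer points with at most one coordinate $\equiv0$. A vertex is a *double point* if it has such a coordinate, and a *triple point* otherwise. The angles at a triple point are all $\pi/3$. At a double point they alternate between $\pi/3$ and $2\pi/3$.

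Let $U$ be the complement of the complexified lines in the complexification of $E$. Applying $t\mapsto e^{2\pi it/N}$ to each coordinate gives a covering $U\to M_{N,d}$.

*Proof of Theorem 1(a).* For $d=2$, the triangle with vertices $(0,1,1)$, $(1,0,1)$, $(1,1,0)$ is a chamber, and its vertices are double points. So the meridians of its three sides, based in this chamber, commute pairwise.

The winding numbers of $u_1-\zeta$, $u_2-\zeta$, $u_3-\zeta$ send these meridians to a basis of $\mathbb Z^3$. Hence $\mathbb Z^3$ is a retract of $\pi_1(M_{N,2})$, and this group has nonzero third cohomology. A smooth affine surface has the homotopy type of a 2-complex, so $M_{N,2}$ is not aspherical. ∎

*Proof of Corollary 2 from Theorem 1.* Both $d$ and $2$ are units modulo $N$, so some automorphism of $\mathbb C$ sends $\zeta^d$ to $\zeta^2$. It permutes the nontrivial $N$-th roots of unity. Therefore it carries $\mathcal A_{N,d}$ to $\mathcal A_{N,2}$ and $\Delta_{N,d}$ to $\Delta_{N,2}$, preserving incidences, layers and characters. The complement of the cone over $\mathcal A_{N,d}$ is $M_{N,d}\times\mathbb C^*$. This proves 1–3.

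Conjugate varieties have isomorphic étale fundamental groups. So $\widehat G$ is isomorphic to the profinite completion of $\pi_1(M_{N,2})$, which retracts onto $\widehat{\mathbb Z}^3$. Hence $H^3(\widehat G;\mathbb F_\ell)\neq0$. On the other hand, $H^3(G;\mathbb F_\ell)=H^3(M_{N,d};\mathbb F_\ell)=0$. ∎

For the rest of the paper, assume that $\|d\|\ge260$ and that $U$ is not aspherical. In particular $N\ge520$. We derive a contradiction.

## 3. Spherical diagrams

### 3.1. The complex

For a vertex, edge or chamber $\tau$ of $E$, let $U_\tau$ be the set of points of $U$ whose real part lies in the open star of $\tau$. Let $V_\tau\supset U$ be the complement of only those complexified lines that contain $\tau$.

The open star is star-shaped about a point of $\tau$, and it meets only lines containing $\tau$. By scaling, $U_\tau\to V_\tau$ is a homotopy equivalence. The space $V_\tau$ is aspherical, being the complement of at most three concurrent lines. Since $U_\tau\subset U\subset V_\tau$, the group $\pi_1(U_\tau)$ injects into $\pi_1(U)$.

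It follows that the components of the preimages of the $U_\tau$ in the universal cover $\widetilde U$ are contractible. They form a point-finite open cover in which the intersection of any two members is a union of members. By McCord's theorem [Mc], a space with such a cover is weakly equivalent to the order complex of the cover.

A component over a chamber lies in exactly one component over each edge and each vertex of that chamber. So the order complex is the barycentric subdivision of a polygonal 2-complex $D$. There is a projection $D\to E$ that is an isomorphism on each closed cell.

A *spherical diagram* is a combinatorial map $\Sigma\to D$, where $\Sigma$ is a cell decomposition of $S^2$. It is *reduced* if the two faces on either side of each edge map to different 2-cells of $D$. A 2-complex with no reduced spherical diagram is aspherical [Ge]. So a reduced diagram $\Sigma$ exists, and we fix one. We call a vertex of $\Sigma$ double or triple according to its image in $E$.

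### 3.2. Exponents

Consider crossing an edge of $\Sigma$ from one face to the other. Let $e$ be the image of this edge in $E$, and let $f$ be a real affine equation of the line containing $e$.

The two faces determine lifts of real chambers to one copy of the universal cover of $U_e$. Along a path from the first lift to the second, $\arg f$ changes by $k\pi$ for some integer $k$. We call $k$ the *exponent* of the crossing. Reversing the crossing negates $k$.

The winding number of $f$ identifies $\pi_1(U_e)$ with $\mathbb Z$. Since $\Sigma$ is reduced, it follows that $k\neq0$. If $k$ is even, both faces lie over the same chamber, and we call the edge a *fold*. If $k$ is odd, they lie over the two different chambers adjacent to $e$.

**Lemma 3.** *Let $k_1,\dots,k_L$ be the exponents read in one turn around a vertex $v$ of $\Sigma$.*

1. *The exponents of the edges lying over any one line sum to zero.*
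2. *If $v$ is double, then $L\ge4$. If $L=4$, the sequence has the form $(k,l,-k,-l)$.*
3. *If $v$ is triple, then $L$ is even, $L\ge6$, and some exponent is odd. If $L=6$, the sequence is, up to cyclic shift,*
$$(k,\eta,\eta,-k,-\eta,-\eta)\qquad\text{with }\eta=\pm1 .$$

The bound $L\geq6$ is due to Appel and Schupp [AS].

*Proof.* Let $p$ be the image of $v$. The crossing paths concatenate to a null-homotopic loop in $U_p$. Taking winding numbers gives 1. At a double vertex the edges lie alternately over the two lines, so 2 follows.

At a triple point, $V_p$ is the space of three distinct labelled points in $\mathbb C$ modulo translation. Let $\alpha,\beta$ be the standard generators of the braid group $B_3$. Each chamber at $p$ has one wall of type $\alpha$ and one of type $\beta$. So $L$ is even, and
$$\alpha^{k_1}\beta^{k_2}\cdots\beta^{k_L}=1 .$$

Represent $B_3$ by $\alpha\mapsto\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\beta\mapsto\left(\begin{smallmatrix}1&0\\-1&1\end{smallmatrix}\right)$. By Sanov's theorem, the squares of these matrices freely generate a free group. So some exponent is odd. Next,
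$$
\alpha^a\beta^b\alpha^c\mapsto\begin{pmatrix}1-ab&a+c-abc\\-b&1-bc\end{pmatrix},\qquad
\beta^{c'}\alpha^{b'}\beta^{a'}\mapsto\begin{pmatrix}1-a'b'&b'\\a'b'c'-a'-c'&1-b'c'\end{pmatrix}.
$$
A relation with $L\le4$ has the form $\alpha^a\beta^b\alpha^c=\beta^{c'}$ with $ab\ne0$. The upper left entries rule this out.

If $L=6$, write the sequence as $(a,b,c,-a',-b',-c')$. The two matrices are equal, so
$$ab=a'b',\qquad bc=b'c',\qquad a+c-b'=abc,\qquad a'+c'-b=a'b'c' .$$
The exponents sum to zero, so the last two equations give $abc=a'b'c'$. The first two then give $(a',b',c')=(a,b,c)$, and hence $b(1+ac)=a+c$.

Since $b\neq0$ and $(1+ac)^2-(a+c)^2=(a^2-1)(c^2-1)$, one of $a,c$ is $\pm1$. If $a=\pm1$, then $b=a$ or $c=-a$. If $c=\pm1$, then $b=c$ or $c=-a$. In each case, two consecutive terms of $(a,b,c,-a,-b,-c)$ equal the same $\eta=\pm1$. ∎

Call a triple vertex *flat* if $L=6$.

### 3.3. Signs

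The *sign* of an edge that is not a fold is the sign of its exponent, when the edge is crossed in the direction in which the coordinate defining its line increases.

Around a triple point of $E$, the six crossings are alternately increasing and decreasing. So two consecutive odd edges with equal exponents have opposite signs. Lemma 3 now gives three rules.

**(A)** At a vertex with no folds and total angle $2\pi$, opposite edges have the same sign.

**(B)** If such a vertex is triple, its three lines do not all have the same sign.

**(C)** A flat vertex with folds has exactly two folds, and they are opposite edges. The two edges on either side of these folds have opposite signs.

## 4. Sheets and weights

Cut $\Sigma$ along all its folds. The resulting compact surfaces are the *sheets*. We pull back the metric of $E$ to each sheet.

At a vertex with folds, the faces between two consecutive folds form a *corner* of a sheet. Its *size* $s$ is its total angle divided by $\pi/3$. Straight corners, which have $s=3$, count as corners. Two corners at a vertex are *neighbours* if a fold separates them.

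As we go around a vertex, the image in $E$ reverses direction at each fold. So the number of corners at the vertex is even, and their sizes satisfy
$$s_1-s_2+s_3-\cdots\equiv0\pmod 6. \tag{1}$$

An interior vertex of a sheet $F$ has angle $2\pi r$ for some integer $r\ge1$. Let $B(F)\geq0$ be the sum of the numbers $r-1$. The Gauss–Bonnet formula reads
$$\sum_{\text{corners of }F}(3-s)=6\chi(F)+6B(F). \tag{2}$$
In particular, no sheet is the whole sphere. So every sheet is a planar surface with boundary.

### 4.1. The weights

Call a vertex $p$ of $E$ *special* if two of its coordinates are both $\equiv1$ or both $\equiv-1$. A special point is triple. It is the apex of a triangular chamber $H(p)$ whose other two vertices are double points.

For example, for $p=(1,1,d-2)$ these two vertices are $(0,1,d-1)$ and $(1,0,d-1)$. In general, the two distinguished coordinates decrease from $p$ into $H(p)$ if they are $\equiv1$, and increase if they are $\equiv-1$. The side of $H(p)$ opposite $p$ is its *base*.

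A *flap* is a sheet consisting of a single face over some $H(p)$. Its corner over $p$ is a *tip*. A *curl* is a corner of size 7 whose neighbours on both sides are tips, possibly the same tip.

We give each corner a weight $w$ as follows.

| Vertex | Weight of a corner of size $s$ |
|---|---|
| double, at least four folds | $2$ |
| double, two folds | $2$ if $s\le2$; $\;4$ if $3\le s\le5$; $\;6$ if $s\ge6$ |
| triple, flat | $4$ |
| triple, not flat | $4$ if $s=5$; $\;\min(s,8)$ otherwise |

At a non-flat vertex over a special point $p$, we make four exceptions:

- **(E1)** A tip has weight $0$.
- **(E2)** A corner of size 1 over either of the two chambers next to $H(p)$ has weight $2$.
- **(E3)** A corner of size 3 containing a face over $H(p)$ has weight $4$.
- **(E4)** A curl has weight $8$.

**Lemma 4.** *At every vertex with folds, the weights sum to at least 8.*

*Proof.* This is clear at flat vertices, and at double vertices with at least four folds.

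At a double vertex with two folds, the two sizes are congruent modulo 6 by (1). They are not both at most 2, because $L\ge4$. So either both are at least 3, or one is at least 7. In both cases the sum is at least 8.

Now take a non-flat triple vertex. The sizes of its corners sum to the even number $L\ge8$.

*Suppose there is no tip.* The exceptions then only increase weights, so we may ignore them. The claim is clear if some size is at least 8, or if the number of corners of size 5 is not exactly one. In the remaining case the weights sum to $L-1$, so we must exclude $L=8$. If $L=8$, then by (1) the two alternating classes of corners have total sizes 7 and 1. The two classes have equally many corners, so each is a single corner. Then no corner has size 5, a contradiction.

*Suppose there is a tip.* Put $H=H(p)$. Call a corner of size 1 over $H$ an *$H$-corner*. Some exponent is odd, so not all corners are $H$-corners.

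A *block* is a maximal run $C_1,\dots,C_n$ of consecutive corners that are not $H$-corners. Let $s_1,\dots,s_n$ be their sizes. A block begins and ends with a face over $H$, so $s_1,s_n\ge2$. We use two observations.

- A corner of size at least 3 containing a face over $H$ has weight at least 4.
- If $s_1=2$, then $C_1$ has weight 2, and $C_2$ begins over a chamber next to $H$. So $C_2$ has weight at least 2.

Hence a block has an initial part of weight at least 4. This part is $C_1$ if $s_1\geq3$, and it is $C_1,C_2$ if $s_1=2$. In the same way it has a final part of weight at least 4. There are three cases.

- **$n\ge3$.** The initial and final parts are disjoint unless $n=3$ and $s_1=s_3=2$. In that case $s_2\equiv3\pmod6$ and $C_2$ passes over $H$, so the weights are at least $2,4,2$. The block always weighs at least 8.
- **$n=2$.** Here $s_1\equiv s_2\pmod6$. The block weighs at least 8 unless $s_1=s_2=2$, in which case it weighs 4.
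- **$n=1$.** Here $s_1\equiv1\pmod6$. The block weighs 8 unless $s_1=7$ and $C_1$ is not a curl. In that case it weighs 7, and it has a neighbouring $H$-corner of weight 1.

So the total is at least 8 unless there is only one block and its sizes are $(2,2)$. But then exactly one edge at the vertex lies over the line through $p$ that does not bound $H$. This contradicts Lemma 3(1). ∎

### 4.2. A sheet with little slack

Define the *slack* of a corner to be $\sigma=s+1-w$. The definition of the weights gives the following facts.

**(S1)** Always $\sigma\ge0$. A corner with $\sigma=0$ is one of the following:

- a corner of size 1, either at a double vertex or of type (E2);
- a corner of size 3, either at a double vertex, at a flat vertex, or of type (E3);
- a curl.

**(S2)** A corner of odd size with $\sigma=1$ lies at a triple vertex and has size 1, 3 or 7.

**(S3)** At a double vertex, a neighbour of a corner of size 1 has size 1 or slack at least 2.

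To see (S3), note that the neighbour begins with a face of angle $\pi/3$, so its size is not 2. If there are at least four folds, then $\sigma=s-1$. If there are two folds and $s>1$, then $s\ge7$ by (1), and $\sigma=s-5$.

**Proposition 5.** *Some sheet $F$ is a disc with $B(F)=0$ and total slack at most 1.*

*Proof.* The number of corners is twice the number of folds. So Euler's formula for the graph of folds can be written as
$$
16=\sum_{v}\Bigl(8-\sum_{\text{corners at }v}w\Bigr)+\sum_F\Bigl(8\chi(F)-\sum_{\text{corners of }F}(4-w)\Bigr),
$$
where $v$ runs over the vertices with folds. The first sum is at most 0 by Lemma 4. Since $4-w=3-s+\sigma$, formula (2) shows that the term of a sheet $F$ equals
$$2\chi(F)-6B(F)-\sum_{\text{corners of }F}\sigma .$$
This must be positive for some $F$, and $\chi(F)\le1$. ∎

## 5. No such sheet exists

Fix $F$ as in Proposition 5. Orient it so that $F\to E$ preserves orientation. Rules (A) and (B) apply at all its interior vertices.

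### 5.1. Removing the curls

Consider a curl of $F$ over $p$, and call $H(p)$ a *curl triangle*. The first and last faces of the curl lie over $H(p)$. Each of the two folds bounding the curl is a side of a flap and ends at a double vertex. By (S3), the corner of $F$ at that vertex has size 1.

So the boundary of $F$ traverses, in order, the base of $H(p)$, its other two sides, and the base again, always with $H(p)$ on the left. Delete the last three of these four edges. This removes one positive loop around $H(p)$. It also removes three corners of sizes $1,7,1$, whose total contribution to (2) is zero.

Different curls involve different faces over the curl triangles, so we can do this for all curls at once. Let $\gamma$ be the resulting closed path in $E$. Its corners are the remaining corners of $F$.

Let $C$ be a chamber. Let $W(C)$ be the winding number of $\gamma$ around $C$, and let $n(C)$ be the number of curls whose triangle is $C$. By degree theory, $F$ has $W(C)+n(C)$ faces over $C$. It has at least $2n(C)$ such faces, so $W(C)\ge n(C)$. Therefore:

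**(W)** $W(C)\ge0$ for every chamber, and $W(C)\ge1$ if $F$ has a face over $C$.

At most one corner of $F$ has nonzero slack. All the others have odd size by (S1). By (2), the exceptional corner has odd size too. By (S2), the corners of $\gamma$ therefore have size 1 or 3, except for at most one corner of size 7.

Call the corners of size 1 *acute*. Since $\sum(3-s)=6$, there are two cases.

- **Case I.** The path $\gamma$ has three acute corners, and all its other corners are straight. It bounds an equilateral triangle.
- **Case II.** The path $\gamma$ has five acute corners and one corner of size 7, and all its other corners are straight. The corner of size 7 lies over a triple point, and it is the only corner with nonzero slack.

A *side* of $\gamma$ is a maximal straight subpath, and its *index* is the index of its line. We measure lengths so that adjacent integer points are at distance 1.

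The coordinate defining a side either increases or decreases towards the left of $\gamma$. Two sides that meet at an acute corner behave in the same way, so all sides do. After replacing $(x,y,z,d)$ by $(-x,-y,-z,-d)$ if necessary, we assume that it always increases.

Suppose that sides with indices $i,i'$ meet at an acute corner of zero slack. Then
$$
i+i'\equiv d-\delta\ \text{ with }\delta\in\{0,1\},\qquad\text{and }\delta=1\text{ only if }\{i,i'\}\equiv\{1,d-2\}. \tag{3}
$$
Indeed, at a double point the third coordinate is $\equiv0$, which gives $\delta=0$. Otherwise the corner has type (E2). Two coordinates increase into its angle, so two coordinates decrease into the adjacent chamber $H(p)$. Thus the coordinates of $p$ are $\equiv1,1,d-2$ in some order. The corner is bounded by one line that bounds $H(p)$ and by the line that does not. This gives (3) with $\delta=1$.

### 5.2. The sign obstruction

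Consider a side of $\gamma$, of length $m$, whose two ends are acute corners of zero slack. Call it the *bottom*, and call the two adjacent sides the *legs*.

Permute the coordinates so that the bottom lies on $z=c$ and the legs lie on $x=a$ and $y=b$. Then $a+b+c+m=d$. By (3), there are $\delta,\delta'\in\{0,1\}$ with
$$b+m\equiv\delta,\qquad a+m\equiv\delta',\qquad c\equiv d+m-\delta-\delta'. \tag{4}$$

Call $z-c$ the *height*, and consider the lines
$$X_t:\ x=a+t,\qquad Y_t:\ y=b+m-t,\qquad Z_g:\ z=c+g .$$
They meet as follows:

- $X_t$ and $Y_t$ meet on the line $z=c$;
- $Z_g$ and $Y_g$ meet on the line $x=a$;
- $Z_g$ and $X_{m-g}$ meet on the line $y=b$;
- $X_t$, $Y_{t+g}$ and $Z_g$ are concurrent.

**Lemma 6.** *The following three conditions cannot all hold:*

- *$m\ge64$;*
- *the part of $\gamma$ at height less than 64 lies on the bottom and the legs;*
- *all corners of $\gamma$ at height at most 62 have zero slack.*

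*Proof.* Suppose they hold.

*Step 1: two relations between signs.* Let $\Omega$ be the open trapezoid $x>a$, $y>b$, $0<z-c<63$, with the closed curl triangles removed. It misses the image of $\partial F$, and $\gamma$ winds once around each of its points. So $F\to E$ is a homeomorphism over $\Omega$.

Call a line *regular* if its index is $\not\equiv0,\pm1$. A special point lies on only one regular line. The only regular lines meeting a closed triangle $H(p)$ are the line of its base and the parallel line through $p$.

A curl triangle that reaches below height 63 has its base on the bottom or on a leg. It therefore misses every regular line among
$$X_t,\ Y_t\quad(2\le t\le m-2),\qquad Z_g\quad(2\le g\le62).$$
By (A), each of these regular lines has a constant sign in the trapezoid.

Suppose that two of them meet on the bottom or on a leg, at height at most 62. The meeting point is triple and not special, and the corner there has zero slack. By (S1) the vertex is flat. By (C), the two lines have opposite signs.

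Call an integer $t$ *good* if $2\le t\le m-2$ and both $X_t$ and $Y_t$ are regular. For good $t$, put
$$\varepsilon(t)=\operatorname{sign}X_t=-\operatorname{sign}Y_t .$$
Call an integer $g$ *usable* if $3\le g\le62$, the line $Z_g$ is regular, and both $g$ and $m-g$ are good.

Let $g$ be usable. The points where $Z_g$ meets the two legs give
$$\operatorname{sign}Z_g=\varepsilon(g)=-\varepsilon(m-g). \tag{5}$$
Rule (B) at the point $X_t\cap Y_{t+g}\cap Z_g$ then gives
$$t\text{ and }t+g\text{ good},\quad\varepsilon(t)=\varepsilon(g)\quad\Longrightarrow\quad\varepsilon(t+g)=\varepsilon(g). \tag{6}$$

*Step 2: an interval of usable integers.* The regularity of $X_t$ and $Y_t$ excludes at most six residues of $t$. So any seven consecutive integers in $[2,m-2]$ include a good one.

By (4), an integer $g\in[3,62]$ that is not usable satisfies
$$g\equiv m+e\quad(-2\le e\le1)\qquad\text{or}\qquad g\equiv-d-m+\delta+\delta'+e\quad(-1\le e\le1).$$
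If both kinds occurred, adding the two congruences would give $\|d\|\le127$. So the integers of $[3,62]$ that are not usable lie among four consecutive integers.

Hence one of the intervals $[3,12]$ and $[16,62]$ consists of usable integers. Call it $I=[g_0,g_1]$. In both cases $g_1\ge4g_0-2$ and $g_1\ge2g_0+5$. By symmetry, assume that $\varepsilon(g_0)=+$.

*Step 3: $\varepsilon=+$ on $I$.* Suppose not, and let $r\in I$ be least with $\varepsilon(r)=-$. If $r\ge2g_0$, then (6) applied to $r=(r-g_0)+g_0$ gives $\varepsilon(r)=+$. So $r<2g_0$.

By (6), $\varepsilon(2g_0)=+$. So there is an $r'$ with $r\le r'<2g_0$ such that $\varepsilon(r')=-$ and $\varepsilon(r'+1)=+$. The integer
$$r+r'=(r-1)+(r'+1)$$
lies in $I$. By (6), the left expression gives it the sign $-$ and the right expression gives it the sign $+$. This is a contradiction.

*Step 4: $\varepsilon(t)=+$ for every good $t\ge g_0$.* We use induction on $t$, and by Step 3 we may assume $t>g_1$. The seven integers $t-g$ with $g_0\le g\le g_0+6$ are all at least $g_0$, and one of them is good. The corresponding $g$ lies in $I$, so (6) gives $\varepsilon(t)=+$.

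In particular $\varepsilon(m-g_0)=+=\varepsilon(g_0)$. This contradicts (5). ∎

### 5.3. Case I

Let $\gamma$ bound the triangle $T$, of side length $m$. At least two of its acute corners have zero slack.

**Large triangles.** Suppose $m\ge64$. If every straight corner has zero slack, take as bottom a side joining two acute corners of zero slack. This contradicts Lemma 6.

Otherwise, one straight corner has slack 1 and all three acute corners have zero slack. Adding their three congruences (3) gives
$$2(d-m)\equiv3d-e\qquad\text{with }0\le e\le3 .$$
So $2m\ge257$, and $m/2>64$. The exceptional straight corner is at distance at least $m/2$ from one end of its side. Take as bottom the other side through that end. The exceptional corner then has height greater than 64, which again contradicts Lemma 6.

**Small triangles.** Suppose $m\le63$. Take as bottom a side joining two acute corners of zero slack. By (4), none of $a,b,c$ is $\equiv1$. So (3) gives $\delta=\delta'=0$.

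Modulo $N$, the coordinates $x$ and $y$ therefore range over $[-m,0]$ on $T$, and $z$ ranges over $[d+m,d+2m]$. Every integer point of $T$ other than the two ends of the bottom is triple. The apex is congruent to $(-m,-m,d+2m)$.

If $m=1$, the apex $p$ is special and $T=H(p)$. By (W), all faces of $F$ lie over $T$. So $F$ has no odd edges and is a flap. But the tip of a flap has slack 2, a contradiction.

If $m\ge2$, the apex is not special, so its corner has slack 1. All other corners then have zero slack. A special point $p$ of $T$ must have $x\equiv y\equiv-1$. Such a point exists only for $m=2$. It is then the midpoint of the bottom, and $H(p)$ lies outside $T$.

By (W), it follows that $F$ has no curls and no corners of type (E3). So $F$ maps homeomorphically onto $T$, and all its straight corners are at flat vertices.

Consequently, the derivation of (5) and (6) applies with $g=1$, and with every $t\in[1,m-1]$ counted as good. Relation (6) gives $\varepsilon(m-1)=\varepsilon(1)$, while (5) gives $\varepsilon(m-1)=-\varepsilon(1)$. This is a contradiction.

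### 5.4. Case II

Let $q$ be the image of the corner of size 7. Starting from $q$, let the sides of $\gamma$ be $L_0,\dots,L_5$, with indices $i_0,\dots,i_5$. By (3),
$$i_{j-1}+i_j\equiv d-\delta_j\qquad(1\le j\le5).$$

If every $\delta_j$ were zero, the alternating sum of these congruences would give $i_0+i_5\equiv d$. Then the third coordinate of $q$ would be $\equiv0$, whereas $q$ is triple.

So two consecutive indices are congruent to $1$ and $d-2$, in some order. Also $i_{j+2}-i_j\equiv0$ or $\pm1$. Hence, modulo $N$, one of $i_0,i_3$ is within 2 of $1$, and the other is within 2 of $d-2$. It follows that
$$\|i_0-i_3\|\ge253 .$$

The sides $L_0$ and $L_3$ are parallel. Say they lie on $z=i_0$ and $z=i_3$. Along $\gamma$, the coordinate $z$ increases on $L_1$ and $L_4$, and it decreases on $L_2$ and $L_5$. So $L_0$, $L_1$ and $L_5$ lie in the half-plane $z\ge i_0$.

The corner of size 7 has faces over all six chambers at $q$. By (W), the path $\gamma$ must enter the half-plane $z<i_0$. Hence $h=i_0-i_3$ is positive, and so $h\ge253$.

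Take $L_3$ as the bottom, with legs $L_2$ and $L_4$, and let $m$ be its length. The part of $\gamma$ at height less than $h$ lies on these three sides, and all its corners have zero slack.

If $m<h$, the legs cross at height $m$. The region between them just above the crossing then has winding number $-1$, contrary to (W). So $m\ge h\ge253$, which contradicts Lemma 6.

Both cases are impossible. Therefore $U$ is aspherical, and so is $M_{N,d}$. This proves Theorem 1(b). ∎
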